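\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand\Alt{\mathrm{Alt}} \newcommand\Sym{\mathrm{Sym}} \newcommand\AGL{\mathrm{AGL}} \newcommand\SL{\mathrm{SL}}
\newcommand\F{\mathbb{F}} \newcommand\Z{\mathbb{Z}} \newcommand\B{\mathcal{B}} \newcommand\tr{\mathrm{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=*}

\begin{document}

\title[Strong approximation for the Markoff equation]{Strong approximation for the Markoff equation with composite moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong approximation for the Markoff equation $x^2+y^2+z^2=xyz$ away from a finite set of primes: if all prime divisors of $N$ exceed an absolute constant, then every solution modulo $N$ that is nonzero modulo each of them lifts to a solution in positive integers. This was known for prime powers, and for square-free $N$ under an extra hypothesis on the prime divisors congruent to $3$ modulo $4$. The main step shows that every primitive quotient of the action of the Markoff group on the solutions up to sign, modulo a large prime, is the natural action of an alternating or symmetric group. As an application, we determine which residue classes modulo such $N$ contain Markoff numbers.
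\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The \emph{Markoff surface} $X$ is defined by the equation
\begin{equation}\label{eq:markoff}
x^2+y^2+z^2=xyz,
\end{equation}
and the \emph{Markoff group} $\Gamma$ is the group of polynomial maps generated by the permutations of the coordinates and the Vieta involution $(x,y,z)\mapsto(x,y,xy-z)$. By a theorem of Markoff~\cite{Markoff}, the solutions of~\eqref{eq:markoff} in positive integers form the $\Gamma$-orbit of $(3,3,3)$. One third of a coordinate of such a solution is called a \emph{Markoff number}. For a positive integer $N$, let $X^*(N)$ be the set of solutions modulo $N$ that differ from $(0,0,0)$ modulo every prime divisor of $N$. When $3\nmid N$, all elements of $X^*(N)$ lift to positive solutions if and only if $\Gamma$ is transitive on $X^*(N)$. The \emph{strong approximation problem} asks whether this is the case.

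For prime moduli, transitivity was conjectured by Baragar~\cite{Baragar}. Bourgain, Gamburd and Sarnak~\cite{BGS1,BGS2} proved it outside a sparse set of primes, and Chen~\cite{Chen} showed that there are only finitely many exceptions; Martin~\cite{Martin} later gave an elementary proof of the divisibility theorem on which this rests. Transitivity is now known for all primes $p>10^{393}$~\cite{EFLMT}, and by computation for $5\leq p<10^6$~\cite{Brown}. The passage from a prime to its powers is due to Bourgain, Gamburd and Sarnak, and another proof was given by Jang~\cite{Jang}. For recent work on related surfaces with prime moduli, see~\cite{KN}.

Moduli with several prime divisors pose a different problem, because the actions modulo two primes might have a common quotient. The closest earlier work is that of Meiri and Puder~\cite{MP}. For an odd prime $p$, let $Y(p)$ be the quotient of $X^*(p)$ by the group of order $4$ that changes the signs of an even number of coordinates. Meiri and Puder proved that $\Gamma$ is transitive on $X^*(N)$ for square-free $N$, provided that it is \emph{primitive} on $Y(p)$ for each prime $p\mid N$. They deduced primitivity from transitivity when $p\equiv1\pmod4$, and when $p\equiv3\pmod4$ and $(3+\sqrt5)/2$ has multiplicative order at least $32\sqrt{p+1}$ in $\F_{p^2}$. This order condition holds for a set of primes of density one, but the set of exceptions is not known to be finite. To our knowledge, it has therefore remained open whether strong approximation holds for all moduli free of small primes, even in the square-free case.

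We answer this question affirmatively, for arbitrary moduli. Call a prime $p$ \emph{admissible} if $p>1100$ and $\Gamma$ is transitive on $X^*(p)$. For each admissible $p$, fix a $\Gamma$-invariant partition $\B_p$ of $Y(p)$ that has at least two blocks and is as coarse as possible subject to this. Thus $\Gamma$ acts primitively on $\B_p$.

\begin{theorem}\label{thm:main}
Let $N$ be a positive integer all of whose prime divisors are admissible. Then the following statements hold:
\begin{enumerate}
\item\label{item:giant} For each prime $p\mid N$, we have $|\B_p|\geq p$, and the group induced by $\Gamma$ on $\B_p$ is $\Alt(\B_p)$ or $\Sym(\B_p)$.
\item\label{item:normal} A normal subgroup of $\Gamma$ is transitive on $X^*(N)$ if and only if it acts nontrivially on $\B_p$ for every prime $p\mid N$.
\item\label{item:transitive} $\Gamma$ is transitive on $X^*(N)$.
\end{enumerate}
\end{theorem}

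\begin{remark}
Let $\Delta$ be a subgroup of finite index $d$ in $\Gamma$. Its core has index dividing $d!$, and so acts nontrivially on $\B_p$ whenever $p>d$, by part~\ref{item:giant}. Hence $\Delta$ is transitive on $X^*(N)$ if all prime divisors of $N$ are admissible and exceed $d$.
\end{remark}

Let $p_0\geq1100$ be such that every prime greater than $p_0$ is admissible. It exists by~\cite{BGS2,Chen}, and one may take $p_0=10^{393}$ by~\cite{EFLMT}. We obtain the following unconditional result, in which $X^*(\Z_p)$ is the set of $p$-adic solutions that are nonzero modulo $p$.

\begin{corollary}\label{cor:strong}
Let $\mathcal M$ be the set of solutions of~\eqref{eq:markoff} in positive integers.
\begin{enumerate}
\item\label{item:lift} If every prime divisor of $N$ exceeds $p_0$, then the reduction map $\mathcal M\to X^*(N)$ is surjective. Equivalently, $\mathcal M$ is dense in $\prod_{p>p_0}X^*(\Z_p)$.
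\item\label{item:adelic} With $c=p_0^3$, the closure of $\mathcal M$ in $\prod_pX(\Z_p)$ is $Z\times\prod_{p>c}X^*(\Z_p)$, where $Z$ is its closure in $\prod_{p\leq c}X(\Z_p)$.
\end{enumerate}
\end{corollary}

Frobenius~\cite{Frobenius} observed that Markoff numbers avoid three residue classes modulo each prime $p>3$ with $p\equiv3\pmod4$. For the moduli of Theorem~\ref{thm:main}, there are no other congruence restrictions.

\begin{corollary}\label{cor:numbers}
Let $N$ be a positive integer all of whose prime divisors are admissible, and let $a$ be an integer. Then the following are equivalent:
\begin{enumerate}
\item\label{item:one} some Markoff number is congruent to $a$ modulo $N$;
\item\label{item:many} infinitely many Markoff numbers are congruent to $a$ modulo $N$;
\item\label{item:local} $3a\not\equiv0,\pm2\pmod p$ for every prime $p\mid N$ with $p\equiv3\pmod4$.
\end{enumerate}
\end{corollary}

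Our strategy has a parallel in the work of Cao, Lv and Xia~\cite{CLX} on Cayley graphs of almost simple groups with a normal connection set $S$. They call a coset of the socle \emph{partial} if it meets both $S$ and its complement, and they show that such a coset is rigid: no nontrivial translation preserves its intersection with $S$~\cite[Lemma~3.1]{CLX}. Partial cosets then control the blocks of imprimitivity. The classification of primitive groups is applied to a primitive section instead of the whole group, and what is left is absorbed into a wreath product.

Here a solution modulo $p$ is a triple $(\tr A,\tr B,\tr AB)$ with $A,B\in\SL_2(p)$. The socle cosets are analogous to cosets $B\langle A\rangle$ of maximal tori, and $S$ to the normal set of split semisimple elements. Lemma~\ref{lem:rigidity} is the corresponding rigidity statement. It makes the primitive quotient $\B_p$ so large that the action inside the blocks is harmless, and this is why primitivity on $Y(p)$ is never needed. Several tools come from Meiri and Puder~\cite{MP}, who sorted coordinates into split and nonsplit types, applied Weil's bound along conics, and used the classification of finite simple groups to recognize the groups and to separate the primes. In particular, Lemmas~\ref{lem:partial} and~\ref{lem:rigidity} are variants of their arguments.

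Section~\ref{sec:preliminaries} contains the facts we need on $\Gamma$, on conics and on permutation groups. Theorem~\ref{thm:main} is proved in Section~\ref{sec:transitivity}, and its corollaries in Section~\ref{sec:applications}. Section~\ref{sec:concluding} describes what remains open.

\section{Preliminaries}\label{sec:preliminaries}

Groups act on the right. Let $v_1,v_2,v_3$ be the Vieta involutions that change the first, second and third coordinate, and let $\tau_i$ be the transposition of the two coordinates other than the $i$-th. Put
\[
\rho_1=v_2\tau_1,\quad\rho_2=v_3\tau_2,\quad\rho_3=v_1\tau_3.
\]
Let $R_t$ be the linear map $(a,b)\mapsto(b,tb-a)$, which has trace $t$ and determinant $1$. Then $\rho_1$ fixes $x$ and acts on $(y,z)$ as $R_x$, while $\rho_2$ fixes $y$ and acts on $(z,x)$ as $R_y$, and $\rho_3$ fixes $z$ and acts on $(x,y)$ as $R_z$. The group $\Gamma$ normalizes the group of even sign changes, and so it acts on $Y(p)$.

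\begin{lemma}\label{lem:group}
The following statements hold:
\begin{enumerate}
\item\label{item:lambda} $\Lambda=\langle\rho_1^2,\rho_2^2\rangle$ is normal in $\Gamma$, and $v_1,v_2,v_3$ have a common image in $\Gamma/\Lambda$, which is central.
\item Any two of $\rho_1,\rho_2,\rho_3$ generate the same subgroup $\Gamma^+$, and all three are conjugate in $\Gamma^+$.
\item If $p$ is admissible, then $\Gamma^+$ is transitive on $X^*(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\rho_1^2=v_2v_3$ and $\rho_2^2=v_3v_1$, the group $\Lambda$ consists of the words of even length in the $v_i$. Coordinate permutations permute the $v_i$ by conjugation, and (a) follows. The group $\Gamma^+=\langle\rho_1,\rho_2\rangle$ contains $\Lambda$, and hence contains $\tau_1\tau_2\in\Lambda\rho_1\rho_2$. Conjugation by this element permutes the $\rho_i$ cyclically, which gives (b). Finally, working modulo $\Lambda$ we see that $\Gamma=\langle\tau_1\rangle\Gamma^+$. As $\tau_1$ fixes $(3,3,3)$, this proves (c).
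\end{proof}

Let $p\geq7$ be a prime, and let $\chi$ be the quadratic character of $\F_p$, with $\chi(0)=0$. The \emph{type} of $t\in\F_p$ is $\chi(t^2-4)$. Since $t$ and $-t$ have the same type, each coordinate of a point of $Y(p)$ has a well-defined type. The three integers
\[
n_1=\frac{p-1}2,\quad n_{-1}=\frac{p+1}2,\quad n_0=p
\]
are pairwise coprime. For $x\in\F_p$, let $C_x=\{(y,z)\in\F_p^2\mid y^2-xyz+z^2=-x^2\}$.

\begin{lemma}\label{lem:conics}
Let $x\in\F_p$ have type $\epsilon$.
\begin{enumerate}
\item\label{item:order} $R_x^{n_\epsilon}=\pm I$. Consequently, $\rho_i^{n_\epsilon}$ fixes each point of $Y(p)$ whose $i$-th coordinate has type $\epsilon$.
\item If $x\notin\{0,\pm2\}$, then $C_x$ is a nondegenerate conic with $p-\epsilon$ points.
\item\label{item:frobenius} If $p\equiv3\pmod4$, then no point of $X^*(p)$ has a coordinate in $\{0,\pm2\}$, and $|X^*(p)|<p^2$.
\item\label{item:size} $|Y(p)|\leq p^2/2$.
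\item\label{item:smooth} For $k\geq1$, each fibre of $X^*(p^{k+1})\to X^*(p^k)$ is an affine plane over $\F_p$, on which its stabilizer in $\Gamma$ acts by affine maps.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\epsilon\neq0$, then $R_x$ has distinct eigenvalues $\omega^{\pm1}$ with $\omega^{p-\epsilon}=1$. If $\epsilon=0$, then $R_x$ or $-R_x$ is unipotent. This gives (a). Part (b) is the standard count for a binary quadratic form of discriminant $x^2-4$. For $x=0$ and $x=\pm2$, equation~\eqref{eq:markoff} reads $y^2+z^2=0$ and $(y\mp z)^2=-4$. Thus for $p\equiv3\pmod4$ these values do not occur, and $|X^*(p)|\leq(p-3)(p+1)$, proving (c). A point of $X^*(p)$ has at most one zero coordinate, so the even sign changes act freely. Since $|X^*(p)|\leq2p^2$, we obtain (d).

At a singular point of $X$ we have $2x^2=2y^2=2z^2=xyz$, which together with~\eqref{eq:markoff} forces $x=y=z=0$. Now (e) follows from Taylor expansion to first order, applied to~\eqref{eq:markoff} and to the elements of $\Gamma$.
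\end{proof}

We use Weil's bound~\cite{Weil} in the following form. It is the Riemann hypothesis for the double cover $w^2=F$ of the conic, whose projective closure has genus $0$ and two points at infinity over $\overline{\F}_p$.

\begin{lemma}\label{lem:weil}
Let $x\in\F_p\setminus\{0,\pm2\}$ and $F\in\F_p[y,z]$. Suppose that, over $\overline{\F}_p$, the function $F$ has at most $m$ distinct zeros on the affine conic $C_x$, and that one of them has odd multiplicity. Then
\[
\Bigl|\sum_{P\in C_x}\chi(F(P))\Bigr|\leq m\sqrt p.
\]
\end{lemma}

The next result, due to Guest and Spiga~\cite[Theorem~1.1]{GS}, depends on the classification of finite simple groups.

\begin{lemma}\label{lem:GS}
Let $G$ be a finite primitive permutation group on $\Omega$, and suppose that some $g\in G$ has no cycle of length equal to the order of $g$. Then there are integers $m\geq5$, $k\geq1$ and $r\geq1$ such that $\Omega=\Delta^r$, where $\Delta$ is the set of $k$-subsets of $\{1,\ldots,m\}$, and
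\[
\Alt(m)^r\trianglelefteq G\leq\Sym(m)\wr\Sym(r)
\]
in the product action.
\end{lemma}

Taking complements, we may assume here that $k\leq m/2$. The \emph{support} of a permutation is the set of points that it moves.

\begin{lemma}\label{lem:supports}
Let $m\geq5$ and $1\leq k\leq m/2$, and let $g,h\in\Sym(m)\wr\Sym(r)$ be nontrivial elements with disjoint supports on $\Delta^r$. Then $k=1$, and $g$ and $h$ lie in the same direct factor of the base group $\Sym(m)^r$.
\end{lemma}

\begin{proof}
A \emph{line} in direction $i$ is a set of $|\Delta|$ points that agree outside the $i$-th coordinate. The wreath product permutes the lines, and two points lie on at most one line. Suppose that $g$ sends the $i$-th coordinate to another coordinate. Then $g$ fixes at most one point on each line in direction $i$, and so $h$ fixes all but at most one point of that line. Hence $h$ stabilizes the line and fixes it pointwise. These lines cover $\Delta^r$, so $h=1$, a contradiction.

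By symmetry, both $g=(g_1,\ldots,g_r)$ and $h=(h_1,\ldots,h_r)$ lie in the base group. If $g_i\neq1$ and $h_j\neq1$ with $i\neq j$, then some point is moved by both $g$ and $h$. So they lie in the same factor, say the $i$-th.

Choose $\alpha,\beta\in\{1,\ldots,m\}$ moved by $g_i$ and $h_i$ respectively. The graph with edges $\{\alpha,\alpha^{g_i}\}$ and $\{\beta,\beta^{h_i}\}$ has a bipartition whose classes have size at most $2$. If $k\geq2$, then $m-k\geq2$, and some $k$-subset contains one class and avoids the other. This subset is moved by both $g_i$ and $h_i$, which is impossible. Thus $k=1$.
\end{proof}

\begin{lemma}\label{lem:intersection}
Suppose that a group $G$ induces $\Alt(\Omega)$ or $\Sym(\Omega)$ on a finite set $\Omega$ with $|\Omega|\geq5$. If finitely many normal subgroups of $G$ each act nontrivially on $\Omega$, then their intersection induces a group containing $\Alt(\Omega)$.
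\end{lemma}

\begin{proof}
The image of each of them contains the perfect group $\Alt(\Omega)$, and $[K,L]\leq K\cap L$ for normal subgroups $K$ and $L$.
\end{proof}

\section{Transitivity}\label{sec:transitivity}

In this section, $p$ is always an admissible prime.

\subsection{Prime moduli}

For $i\in\{1,2,3\}$, call a subset of $Y(p)$ \emph{$i$-partial} if the $i$-th coordinates of its points do not all have the same type.

\begin{lemma}\label{lem:partial}
No block of $\B_p$ is $i$-partial for two different values of $i$.
\end{lemma}

\begin{proof}
Suppose that the $i$-th coordinates in a block $B$ include types $\epsilon\neq\delta$. By Lemma~\ref{lem:conics}\ref{item:order}, both $\rho_i^{n_\epsilon}$ and $\rho_i^{n_\delta}$ fix a point of $B$, and so they stabilize $B$. The exponents are coprime, so $\rho_i$ stabilizes $B$. If this happens for two values of $i$, then Lemma~\ref{lem:group} shows that $B$ is stabilized by the transitive group $\Gamma^+$, a contradiction.
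\end{proof}

For $\epsilon=\pm1$, the field $\F_{p^2}$ contains $\varphi(p-\epsilon)>4$ elements $\omega$ of multiplicative order $p-\epsilon$, and at most four of them satisfy $(\omega+\omega^{-1})^2=8$. We may therefore choose $\omega$ so that
\begin{equation}\label{eq:maximal}
\omega\text{ has order }p-\epsilon\quad\text{and}\quad x=\omega+\omega^{-1}\text{ satisfies }x^2\neq8.
\end{equation}
Then $x$ is a nonzero element of $\F_p$ of type $\epsilon$. The group $\langle R_x\rangle$ has order $p-\epsilon$ and acts freely on nonzero vectors, so it is regular on $C_x$. It contains $-I$, and thus the image of $\{x\}\times C_x$ in $Y(p)$ is a single $\rho_1$-cycle of length $n_\epsilon$. The following lemma shows that the pattern of types along this cycle has no nontrivial period, in a strong sense.

\begin{lemma}\label{lem:rigidity}
Let $x$ be as in~\eqref{eq:maximal}, and let $0<j<n_\epsilon$. Then there exists $(y,z)\in C_x$, with image $(y',z')$ under $R_x^j$, such that $y$ and $y'$ have different types and $z$ and $z'$ have different types.
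\end{lemma}

\begin{proof}
Let $y_i$ be the linear form in $(y,z)$ giving the first entry of the image under $R_x^i$. Thus $y_0=y$, $y_1=z$, $y_j=y'$ and $y_{j+1}=z'$. Put $D_i=y_i^2-4$. Choose $\mu\in\overline{\F}_p$ with $\mu^2=x^2/(x^2-4)$. Over $\overline{\F}_p$, the conic is parametrized isomorphically by $s\neq0$, with
\[
y_i=\mu(\omega^is+\omega^{-i}s^{-1}).
\]
Hence
\[
D_i=\mu^2\bigl(\omega^{2i}s^2+\omega^{-2i}s^{-2}-\lambda-\lambda^{-1}\bigr),\quad\text{where }\lambda+\lambda^{-1}=2-16/x^2.
\]
Since $x^2\notin\{4,8\}$, we have $\lambda^4\neq1$. Let $L=\{\lambda,\lambda^{-1}\}$, and let $\eta=\omega^{-2}$, an element of order $n_\epsilon$. Then $D_i$ has exactly four zeros, all simple, given by $s^2\in L\eta^i$.

Let $E$ be the symmetric difference of $L$ and $L\eta^j$. If $E$ were empty, then multiplication by $\eta^j\neq1$ would interchange $\lambda$ and $\lambda^{-1}$, giving $\lambda^4=1$. Thus $0<|E|\leq4<n_\epsilon$, and in particular $E\eta\neq E$. The zeros of odd multiplicity of $D_0D_j$ and $D_1D_{j+1}$ are given by $s^2\in E$ and $s^2\in E\eta$ respectively. So each of these two functions, and also their product, has a zero of odd multiplicity. They have at most $8$, $8$ and $16$ distinct zeros, and Lemma~\ref{lem:weil} yields
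\[
W:=\sum_{C_x}\bigl(1-\chi(D_0D_j)\bigr)\bigl(1-\chi(D_1D_{j+1})\bigr)\geq p-1-32\sqrt p>16,
\]
where the last inequality holds because $p>1100$.

Suppose that the lemma is false. Then at every point of $C_x$ we have $\chi(D_0)=\chi(D_j)$ or $\chi(D_1)=\chi(D_{j+1})$. The corresponding term of $W$ vanishes unless $D_0=0$ or $D_1=0$. This occurs at no more than $8$ points, and at each of them the term is at most $2$. Hence $W\leq16$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:cycles}
On $\B_p$, every cycle of $\rho_1$ has length dividing one of $n_1$, $n_{-1}$ and $p$, and there are cycles of lengths $n_1$ and $n_{-1}$. In particular, $|\B_p|\geq p$, and each block has at most $p/2$ points.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:conics}\ref{item:order}. Let $\epsilon=\pm1$, and consider the cycle of length $n_\epsilon$ on $Y(p)$ given by~\eqref{eq:maximal}. Suppose that two of its points lie in the same block. Applying powers of $\rho_1$, we find $j$ with $0<j<n_\epsilon$ such that every point of the cycle lies in the same block as its image under $\rho_1^j$. By Lemma~\ref{lem:rigidity}, some block is then both $2$-partial and $3$-partial, contrary to Lemma~\ref{lem:partial}. So the cycle maps injectively to $\B_p$. Therefore $|\B_p|\geq n_1+n_{-1}=p$, and the bound on the block size follows from Lemma~\ref{lem:conics}\ref{item:size}.
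\end{proof}

\begin{lemma}\label{lem:giant}
The group $G$ induced by $\Gamma$ on $\B_p$ contains $\Alt(\B_p)$.
\end{lemma}

\begin{proof}
Let $f\in G$ be induced by $\rho_1$. By Lemma~\ref{lem:cycles}, the order of $f$ is divisible by $n_1n_{-1}>p$, whereas its cycles have length at most $p$. So $G$ is as in Lemma~\ref{lem:GS}.

Let $g$ be the product of the cycles of $f$ whose lengths divide $n_1$, and let $h$ be the product of the remaining cycles. Since $n_1$ is coprime to $n_{-1}p$, both are powers of $f$. They are nontrivial and have disjoint supports. Lemma~\ref{lem:supports} shows that $k=1$ and that $f=gh$ lies in a single factor of the base group.

The same then holds for the conjugate of $f$ induced by $\rho_2$, and so the image of $\Gamma^+$ lies in the base group. Since $\rho_1$ and $\rho_2$ are conjugate in $\Gamma^+$, their images lie in the same factor. This factor therefore contains the image of $\Gamma^+$, which is transitive. Hence $r=1$.
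\end{proof}

\subsection{Prime-power moduli}

We begin by constructing a $p$-adic point at which both $\rho_1$ and $\rho_2$ have period prime to $p$. Put $e=p^2-1$.

Let $\bar x\in\F_p\setminus\{\pm2\}$, and let $x\in\Z_p$ be a lift of $\bar x$. Let $\mathcal O$ be the ring of integers of the unramified quadratic extension of $\mathbb Q_p$. The eigenvalues $\omega^{\pm1}$ of $R_x$ lie in $\mathcal O$ and are distinct modulo $p$, so $R_x$ is diagonalizable over $\mathcal O$. Let $\theta\in\mathcal O$ be the $e$-th root of unity congruent to $\omega$ modulo $p$. Since $\theta^p=\theta^{\pm1}$, the element $x_0=\theta+\theta^{-1}$ lies in $\Z_p$. It depends only on $\bar x$, and we call it the \emph{periodic lift} of $\bar x$. It satisfies $R_{x_0}^e=I$. Moreover,
\[
x-x_0=(\omega-\theta)\bigl(1-(\omega\theta)^{-1}\bigr),
\]
where the second factor is a unit. Thus, if $x\not\equiv x_0\pmod{p^2}$, then $\omega^{\pm ej}-1$ has valuation $1+\mathrm{ord}_p(j)$ for all $j\geq1$. Consequently,
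\begin{equation}\label{eq:orbit}
\parbox{0.82\textwidth}{if $x\not\equiv x_0\pmod{p^2}$, then every vector in $(\Z/p^k\Z)^2$ that is nonzero modulo $p$ has an $\langle R_x^e\rangle$-orbit of length $p^{k-1}$.}
\end{equation}

Choose $\bar P=(\bar x,\bar y,\bar z)\in X^*(p)$ with $\bar x\notin\{0,\pm2\}$, $\bar y\neq\pm2$ and $2\bar z\neq\bar x\bar y$. This is possible because the last two conditions exclude at most six points of $C_{\bar x}$. By Hensel's lemma, each lift $(x,y)$ of $(\bar x,\bar y)$, to $\Z_p$ or to $\Z/p^k\Z$, extends to a unique solution lifting $\bar P$. Let
\begin{equation}\label{eq:periodic}
P_0=(x_0,y_0,z_0)\in X^*(\Z_p)
\end{equation}
be the solution so obtained from the periodic lifts of $\bar x$ and $\bar y$. It is fixed by $\rho_1^e$ and $\rho_2^e$.

The next lemma is the known lifting result mentioned in Section~\ref{sec:intro} (see~\cite{Jang}). We include a short proof, which borrows the summation argument of Martin~\cite{Martin}.

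\begin{lemma}\label{lem:power}
For every $k\geq1$, the group $\Gamma$ is transitive on $X^*(p^k)$.
\end{lemma}

\begin{proof}
Let $k\geq2$, and let $U_k$ be the set of points of $X^*(p^k)$ that lift $\bar P$. These points are parametrized by their coordinates $(x,y)$, and $U_k$ is invariant under $\rho_1^e$ and $\rho_2^e$. Exactly $p^{k-1}$ points of $U_k$ have a given first coordinate $x$. If $x\not\equiv x_0\pmod{p^2}$, then by~\eqref{eq:orbit} they form one orbit of $\langle\rho_1^e\rangle$. The analogous statement holds for $y$ and $\rho_2^e$. It follows that every point of $U_k$ not congruent to $P_0$ modulo $p^2$ can be moved to the point with coordinates $(x_0+p,y_0+p)$. It therefore suffices to prove transitivity on $X^*(p^2)$.

Suppose that this fails. Every orbit on $X^*(p^2)$ meets $U_2$, as $p$ is admissible. So the orbit $O$ of $P_0$ meets $U_2$ only in $P_0$, and reduction modulo $p$ is a bijection from $O$ to $X^*(p)$.

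First let $p\equiv3\pmod4$. By Lemma~\ref{lem:conics}\ref{item:frobenius}, all coordinates of points of $O$ are units, and $0<|O|<p^2$. The involution $v_1$ permutes $O$ and replaces $x/(yz)$ by $1-x/(yz)$. Hence $2\sum_Ox/(yz)=|O|$ in $\Z/p^2\Z$, and similarly for the other two coordinates. Summing the identity
\[
\frac x{yz}+\frac y{zx}+\frac z{xy}=1
\]
over $O$ gives $3|O|\equiv2|O|\pmod{p^2}$, a contradiction.

Now let $p\equiv1\pmod4$, and let $i\in\F_p$ satisfy $i^2=-1$. Let $(x,y,z)$ be the point of $O$ above $(2,2i,0)$. Since $\rho_1^p$ fixes $(2,2i,0)$, it must fix $(x,y,z)$. However, $J=R_x-I$ satisfies $J^2=(x-2)R_x\equiv0\pmod p$, and so the binomial theorem gives $R_x^p\equiv I+pJ\pmod{p^2}$. Thus $\rho_1^p$ changes the second coordinate by $p(z-y)\not\equiv0\pmod{p^2}$, again a contradiction.
\end{proof}

The following lemma shows that the single quotient $\B_p$ detects transitivity at every level.

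\begin{lemma}\label{lem:detect}
Let $K$ be a normal subgroup of $\Gamma$ that acts nontrivially on $\B_p$. Then $K$ is transitive on $X^*(p^k)$ for every $k\geq1$.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the set of $K$-orbits on $X^*(p^k)$. By Lemma~\ref{lem:power}, $\Gamma$ acts transitively on $\mathcal Q$. By Lemma~\ref{lem:giant}, $K$ is transitive on $\B_p$, and so each $Q\in\mathcal Q$ maps onto $\B_p$.

Let $\epsilon=\pm1$. By Lemma~\ref{lem:cycles}, some block $B$ lies on a $\rho_1$-cycle of length $n_\epsilon$. The cycle through any point of $B$ then has length divisible by $n_\epsilon$, so all first coordinates in $B$ have type $\epsilon$. Each $Q\in\mathcal Q$ contains a point $(x,y,z)$ above $B$. For this point $R_x^{p-\epsilon}\equiv I\pmod p$, whence
\[
R_x^{(p-\epsilon)p^{k-1}}\equiv I\pmod{p^k}.
\]
Therefore $\rho_1^{(p-\epsilon)p^{k-1}}$ fixes $Q$. Using both values of $\epsilon$, we see that $\rho_1^{2p^{k-1}}$ acts trivially on $\mathcal Q$. So does its conjugate $\rho_2^{2p^{k-1}}$.

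The member of $\mathcal Q$ containing the reduction of the point~\eqref{eq:periodic} is also fixed by $\rho_1^e$ and $\rho_2^e$. As $\gcd(e,2p^{k-1})=2$, it is fixed by $\Lambda$. Since $\Lambda$ is normal in $\Gamma$, it acts trivially on $\mathcal Q$.

By Lemma~\ref{lem:group}\ref{item:lambda}, the $v_i$ now all induce the same central element of the transitive group induced on $\mathcal Q$. This element has a fixed point, because $v_3$ fixes the solution $(5/2,10/3,25/6)\in X^*(\Z_p)$. Hence it is trivial. The member of $\mathcal Q$ containing $(3,3,3)$ is thus fixed by the Vieta involutions as well as by the coordinate permutations, and so $|\mathcal Q|=1$.
\end{proof}

\subsection{General moduli}

It remains to show that different primes do not interact.

\begin{lemma}\label{lem:independent}
Let $\ell<p$ be admissible primes, and let $k\geq1$. Then the kernel $K$ of the action of $\Gamma$ on $X^*(\ell^k)$ acts nontrivially on $\B_p$.
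\end{lemma}

\begin{proof}
Let $H$ be the kernel of the action of $\Gamma$ on $\B_\ell$, and consider the equivariant surjections
\[
X^*(\ell^k)\to\cdots\to X^*(\ell)\to Y(\ell)\to\B_\ell.
\]
For each arrow, the elements acting trivially on the target induce on the source a subgroup of a direct power of $\AGL_2(\ell)$, $\Sym(4)$ or $\Sym(b)$ with $b\leq\ell/2$. This follows from Lemmas~\ref{lem:conics}\ref{item:smooth} and~\ref{lem:cycles}. Hence every prime divisor of $|H/K|$ is at most $\ell$.

Suppose that $K$ acts trivially on $\B_p$. Then $H$ induces on $\B_p$ a group of order prime to $p$, normal in the group induced by $\Gamma$. Since $|\B_p|\geq p$, Lemma~\ref{lem:giant} shows that $H$ acts trivially on $\B_p$. So the group induced by $\Gamma$ on $\B_p$ is a quotient of the group induced on $\B_\ell$. Both are alternating or symmetric groups of degree greater than $6$. The quotient map is therefore an isomorphism, and it is induced by a bijection $\B_\ell\to\B_p$.

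In particular, $\rho_1$ has cycles of lengths $(p+1)/2$ and $(p-1)/2$ on $\B_\ell$. By Lemma~\ref{lem:cycles}, any cycle length on $\B_\ell$ that exceeds $(\ell+1)/2$ equals $\ell$. Hence $(p+1)/2=\ell$. But then $(p-1)/2=\ell-1$ exceeds $(\ell+1)/2$ and differs from $\ell$, a contradiction.
\end{proof}

\begin{proof}[\rm\textbf{Proof of Theorem~\ref{thm:main}}]
Part~\ref{item:giant} follows from Lemmas~\ref{lem:cycles} and~\ref{lem:giant}, and part~\ref{item:transitive} is a special case of part~\ref{item:normal}. For each prime $p\mid N$, the map $X^*(N)\to\B_p$ is surjective by Lemma~\ref{lem:conics}\ref{item:smooth} and the Chinese remainder theorem. So the condition in part~\ref{item:normal} is necessary.

Conversely, let $K$ be a normal subgroup of $\Gamma$ that acts nontrivially on $\B_p$ for all primes $p\mid N$. We use induction on the number of these primes, the case $N=1$ being trivial. Let $p$ be the largest, and write $N=N'p^k$ with $p\nmid N'$. Then
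\[
X^*(N)=X^*(N')\times X^*(p^k),
\]
and $K$ is transitive on $X^*(N')$ by induction. Let $K'$ be the kernel of $K$ on $X^*(N')$. It is the intersection of $K$ with the kernels of $\Gamma$ on the sets $X^*(\ell^j)$, where $\ell^j$ runs over the prime powers exactly dividing $N'$. By Lemmas~\ref{lem:independent} and~\ref{lem:intersection}, the normal subgroup $K'$ of $\Gamma$ acts nontrivially on $\B_p$. Lemma~\ref{lem:detect} then shows that $K'$ is transitive on $X^*(p^k)$. Hence $K$ is transitive on $X^*(N)$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The closure of the positive solutions}

\begin{proof}[\rm\textbf{Proof of Corollary~\ref{cor:strong}}]
Since $\mathcal M$ is the orbit of $(3,3,3)$, part~\ref{item:lift} follows from Theorem~\ref{thm:main}\ref{item:transitive}.

For part~\ref{item:adelic}, let $P\in\mathcal M$. Let $M$ be a positive integer whose prime divisors are at most $c$, and let $N$ be one whose prime divisors exceed $c$. We must show that the elements of $\mathcal M$ congruent to $P$ modulo $M$ map onto $X^*(N)$. For each prime power $\ell^j$ exactly dividing $M$, let $K_\ell$ be the kernel of the action of $\Gamma$ on $(\Z/\ell^j\Z)^3$ if $\ell\leq p_0$, and on $X^*(\ell^j)$ if $\ell>p_0$. In both cases $K_\ell$ fixes $P$ modulo $\ell^j$.

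Let $p$ be a prime divisor of $N$. If $\ell>p_0$, then $K_\ell$ acts nontrivially on $\B_p$ by Lemma~\ref{lem:independent}. If $\ell\leq p_0$, then reduction modulo the successive powers of $\ell$ embeds $\Gamma/K_\ell$ in an iterated wreath product of copies of $\Sym(\ell^3)$. Its order is then prime to $p$, as $p>c\geq\ell^3$, and so $K_\ell$ acts nontrivially on $\B_p$ by Theorem~\ref{thm:main}\ref{item:giant}. By Lemma~\ref{lem:intersection} and Theorem~\ref{thm:main}\ref{item:normal}, the group $\bigcap_{\ell\mid M}K_\ell$ is transitive on $X^*(N)$. The orbit of $P$ under this group provides the required solutions.
\end{proof}

\subsection{Markoff numbers in residue classes}

\begin{proof}[\rm\textbf{Proof of Corollary~\ref{cor:numbers}}]
Clearly~\ref{item:many} implies~\ref{item:one}. A positive solution is nonzero modulo every prime greater than $3$, and so~\ref{item:one} implies~\ref{item:local} by Lemma~\ref{lem:conics}\ref{item:frobenius}.

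Assume~\ref{item:local}, and put $x=3a$. For each prime $p\mid N$, we claim that~\eqref{eq:markoff} has a solution $(y,z)\neq(0,0)$ modulo $p$ at which the partial derivatives $2y-xz$ and $2z-xy$ do not both vanish. If $x\not\equiv0,\pm2\pmod p$, then any point of $C_x$ will do. Otherwise $p\equiv1\pmod4$. With $i^2=-1$, we then take $(y,z)=(1,i)$ if $x\equiv0$, and $(y,z)=(2i,0)$ if $x\equiv\pm2$. By Hensel's lemma and the Chinese remainder theorem, $X^*(N)$ has a point with first coordinate $3a$. Theorem~\ref{thm:main}\ref{item:transitive} lifts it to a positive solution, which proves~\ref{item:one}.

Finally, apply this implication with $Nq$ in place of $N$, where $q\nmid N$ is an admissible prime. It shows that the Markoff numbers congruent to $a$ modulo $N$ occupy at least $q-3$ classes modulo $q$. Since $q$ may be arbitrarily large, \ref{item:many} holds.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

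It is conjectured that $\Gamma$ induces $\Alt(Y(p))$ or $\Sym(Y(p))$ on $Y(p)$ for every prime $p\geq5$; see~\cite{CGMP,MP}. For admissible $p$, Theorem~\ref{thm:main}\ref{item:giant} shows that this conjecture is equivalent to the blocks of $\B_p$ being singletons. We have shown only that they have at most $p/2$ points, and so the conjecture is not settled here. The route to composite moduli in~\cite{MP} went through it, and Theorem~\ref{thm:main} shows that strong approximation does not depend on it.

The explicit bound $1100$ comes from the character sum estimate in Lemma~\ref{lem:rigidity}, and we have not tried to optimize it. The much larger constant $p_0$ reflects only what is known for prime moduli. If Baragar's conjecture is true, then Corollary~\ref{cor:strong} holds with $p_0=1100$. Our argument does not determine the compact set $Z$ in Corollary~\ref{cor:strong}\ref{item:adelic}, which records the behaviour at the remaining finitely many primes.

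Finally, the classification of finite simple groups enters the proof of Theorem~\ref{thm:main} only through Lemma~\ref{lem:GS}. It would be interesting to have an elementary proof of Lemma~\ref{lem:giant}.

\end{document}
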